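# Null Controllability of a Multidimensional Heat-Wave System

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a heat equation and a wave equation on adjacent domains of $\mathbb R^n$, $n\ge2$, coupled through a smooth interface. The control acts only on a subset of the wave domain. When the wave domain is an inclusion, or when the whole domain is convex, we prove null controllability in the full energy space in any time larger than the geometric control time. The geometric condition and the time are sharp, up to grazing rays. The main tool is a Carleman estimate whose weight degenerates on a characteristic surface of the wave equation. We also prove that the variant in which the heat unknown is matched with the wave velocity is never null controllable.

## Introduction

Let $n\ge2$ and let $\Omega\subset\mathbb R^n$ be a smooth bounded domain. Let $\Gamma\subset\Omega$ be a smooth compact hypersurface without boundary that splits $\Omega$ into two connected open sets $\Omega_h$ and $\Omega_w$, one on each side of $\Gamma$. Let $\omega$ be a nonempty relatively open subset of $\overline{\Omega_w}$. We consider the control system

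$$
\begin{aligned}
&\partial_t y=\Delta y &&\text{in }\Omega_h,\\
&\partial_{tt}z=\Delta z+\mathbf 1_\omega f&&\text{in }\Omega_w,\\
&y=z,\quad \partial_r y=\partial_r z&&\text{on }\Gamma,
\end{aligned}\tag{1}
$$

with homogeneous Dirichlet conditions on $\partial\Omega$. Here $r$ is the signed distance to $\Gamma$, positive on the wave side, and $f$ is the control. This is the simplified fluid-structure model of [19, 22, 24].

In dimension one, Zuazua [24] proved null controllability from the wave end by combining sidewise energy estimates with a parabolic Carleman estimate. Zhang and Zuazua [21, 22] treated control from the heat end and a second coupling, $y=\partial_tz$. The control problem in several dimensions was left open in [19, 23]. To our knowledge it has remained open, the multidimensional results being concerned with energy decay [6, 13, 19, 23].

The work [22] inspired the study of wave-heat cascades by Lhachemi, Prieur and Trélat [15, 16]; see also [5]. These controllability results rest on Riesz bases and Ingham-Müntz inequalities, and [15] points to the loss of these tools as the obstacle in higher dimension. Multidimensional results are known when both equations hold on the same domain, as in thermoelasticity [1, 14] or for two uncoupled equations sharing a control (see [18]). Here we return to the interface model.

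The one-dimensional argument does not extend, because the sidewise Cauchy problem for the wave equation is ill-posed when $n\ge2$. Moreover, a heat mode $e^{-\lambda t}$ reaches $\omega$ attenuated by a factor of about $e^{-\lambda\operatorname{dist}(\omega,\Gamma)}$, whereas the usual parabolic arguments are built on a loss $e^{-C\sqrt\lambda}$. We treat this attenuation as a time shift: in a parabolic Carleman weight, we replace $t$ by $t+\operatorname{dist}(x,\Gamma)$ on the wave side. The level sets of the resulting weight approach a characteristic surface, but they can be kept pseudoconvex.

Section 1 states the results. Section 2 proves the Carleman estimates. Section 3 treats high-frequency waves and completes the proof of the main theorem. Section 4 deals with boundary control and with the coupling $y=\partial_tz$.

Weights that are singular in time are due to Fursikov and Imanuvilov [7]. Wave Carleman weights that degenerate on characteristic surfaces appear, for another purpose, in [11]. Section 3 follows the compactness-uniqueness strategy of Bardos, Lebeau and Rauch [2], in the language of defect measures [4, 8, 9].

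## 1. Controllability and observability properties

### 1.1. The operator and its adjoint

Set $u=y$ in $\Omega_h$, $u=z$ in $\Omega_w$, and $\rho=\mathbf 1_{\Omega_w}$. Then (1) reads

$$
Lu=\mathbf 1_\omega f\ \text{ in }\Omega,\qquad L=\rho\,\partial_t^2+(1-\rho)\,\partial_t-\Delta .
$$

The state $\mathcal X=(u,\partial_tz)$ belongs to

$$
\mathcal H=H^1_0(\Omega)\times L^2(\Omega_w),\qquad \|(u_0,u_1)\|_{\mathcal H}^2=\int_\Omega|\nabla u_0|^2+\int_{\Omega_w}|u_1|^2 .
$$

We have $\dot{\mathcal X}=\mathcal A\mathcal X+\mathcal Bf$, where $\mathcal Bf=(0,\mathbf 1_\omega f)$ and

$$
\mathcal A(u_0,u_1)=\big((1-\rho)\Delta u_0+\rho u_1,\ \Delta u_0|_{\Omega_w}\big).
$$

The domain of $\mathcal A$ consists of the states with $u_0\in H^2(\Omega)$ and $\mathcal A(u_0,u_1)\in\mathcal H$. Let $\mathcal J(u_0,u_1)=(u_0,-u_1)$.

**Lemma 1.** *The operator $\mathcal A$ generates a contraction semigroup, and $\mathcal A^*=\mathcal J\mathcal A\mathcal J$.*

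*Proof.* Green's formula gives

$$
\langle\mathcal A(u_0,u_1),\mathcal J(u_0',u_1')\rangle=-\int_{\Omega_h}\Delta u_0\,\Delta u_0'-\int_{\Omega_w}(u_1\Delta u_0'+u_1'\Delta u_0).
$$

Hence $\mathcal A$ is dissipative and $\mathcal J\mathcal A$ is symmetric. Solving $\mathcal A\mathcal X=\mathcal X'$ amounts to solving a Dirichlet problem in $\Omega$, so $\mathcal A$ has a bounded inverse. Both claims follow. ∎

A solution with $f=0$ is called *free*. Its energy $E(t)=\|\mathcal X(t)\|^2_{\mathcal H}$ satisfies

$$
E(s)-E(t)=2\int_s^t\!\!\int_{\Omega_h}|\partial_ty|^2 .\tag{2}
$$

Data in the dense subspace $\bigcap_kD(\mathcal A^k)$ give solutions that are $C^\infty$ in time with values in $H^2(\Omega)$. We carry out computations on these solutions and extend the estimates by density.

By Lemma 1 and duality, (1) is null controllable in time $T$ if and only if all free solutions satisfy

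$$
E(T)\le C\int_0^T\!\!\int_\omega|\partial_tz|^2 .\tag{3}
$$

Let $d(x)=\operatorname{dist}(x,\Gamma)$ on $\overline{\Omega_w}$ and $d=0$ on $\overline{\Omega_h}$. We set

$$
Q_s=\{(t,x)\in\mathbb R\times\Omega\mid t+d(x)>s\}.
$$

**Lemma 2.** *Let $u$ be a free solution on $[t_-,t_+]$ and let $s\in[t_-,t_+]$. Then*

$$
\|u\|^2_{H^1(Q_s\cap\{t_-<t<t_+\})}\le CE(s),
$$

*where $C$ depends only on $\Omega$ and $t_+-t_-$. Moreover, a finite-energy solution of the wave equation in $\Omega_w$ that vanishes on $\partial\Omega_w\setminus\Gamma$ is determined in $Q_s\cap\{t<s\}$ by its Cauchy data at time $s$.*

*Proof.* Let $\chi$ be nondecreasing and vanish on $(-\infty,0]$. For $t\le s$, the function $\chi(t+d-s)$ vanishes on $\Gamma$. Since $|\nabla d|\le1$, the quantity $\int_{\Omega_w}\chi(t+d-s)|\nabla_{t,x}z|^2$ is nondecreasing in $t\le s$. Therefore

$$
\int_{\{d>s-t\}}|\nabla_{t,x}z(t)|^2\le\int_{\Omega_w}|\nabla_{t,x}z(s)|^2\qquad(t\le s).
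$$

For $t\ge s$ we use (2). The $L^2$ norm of $u$ is estimated by integrating $\partial_tu$ from time $s$. ∎

### 1.2. Controllability

A *ray* is a unit-speed generalized geodesic of $\overline{\Omega_w}$ in the sense of Melrose and Sjöstrand [10, Section 24.3]. Rays reflect on the whole of $\partial\Omega_w$, including $\Gamma$. The geometric control time is

$$
T_\omega=\inf\{T>0\mid\text{every ray meets }\omega\text{ at some time in }(0,T)\}.
$$

We say that $x\in\Omega_w$ *sees* $\Gamma$ if some segment joining $x$ to a nearest point of $\Gamma$ is contained in $\Omega$. Set

$$
d_0=\inf_\omega d,\qquad d_1=\inf\{d(x)\mid x\in\omega\cap\Omega_w\text{ sees }\Gamma\}.
$$

If $\partial\Omega_w=\Gamma$ (a solid immersed in a fluid), or if $\Omega$ is convex, every point of $\Omega_w$ sees $\Gamma$. In these cases $d_1=d_0$.

**Theorem 1.**

1. *Let $T>T_\omega+d_1-d_0$. For every $\mathcal X_0\in\mathcal H$ there exists $f\in L^2((0,T)\times\omega)$, with $\|f\|_{L^2}\le C\|\mathcal X_0\|_{\mathcal H}$, such that the solution of (1) starting at $\mathcal X_0$ satisfies $\mathcal X(T)=0$. In particular, if $\partial\Omega_w=\Gamma$ or if $\Omega$ is convex, then (1) is null controllable in every time $T>T_\omega$.*

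2. *Assume that $\partial\Omega_w$ has no contact of infinite order with its tangent lines. If some ray avoids $\overline\omega$ during $[0,T]$, then (1) is not null controllable in time $T$.*

**Remark 1.** In the two configurations above, controlling the heat component requires neither a larger control region nor a longer time than the theorem of [2] requires for the wave equation alone. The set $\omega$ need not touch $\Gamma$. For example, $\Omega$ may be a ball, $\Omega_h$ a convex inclusion, and $\omega$ an arbitrarily thin collar of $\partial\Omega$.

The main step is the following estimate, which needs no geometric control condition. It bounds the energy at an earlier time by the energy at a later time and the observation.

**Theorem 2.** *Let $d_1<t_1\le T$. There exists $C>0$ such that every free solution satisfies*

$$
E(t_1)\le C\Big(E(T)+\int_0^T\!\!\int_\omega|\partial_tz|^2\Big).\tag{4}
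$$

### 1.3. Consequence: stabilization

**Corollary 1.** *Assume that $T_\omega$ and $d_1$ are finite. Then the feedback $f=-\partial_tz$ makes (1) exponentially stable in $\mathcal H$. Moreover, any prescribed exponential decay rate is achieved by some bounded linear feedback.*

*Proof.* Let $\tilde E$ be the energy of a closed-loop solution $(\tilde y,\tilde z)$, and let $\mathcal O^2=\int_0^T\!\int_\omega|\partial_t\tilde z|^2$. Then $2\mathcal O^2\le\tilde E(0)-\tilde E(T)$. By Duhamel's formula, this solution differs from the free solution with the same data by at most $\sqrt T\,\mathcal O$ in $C([0,T];\mathcal H)$. Hence (3) gives $\tilde E(T)\le C(\tilde E(0)-\tilde E(T))$, which implies exponential decay.

For any $\alpha>0$, the pair $(\mathcal A+\alpha,\mathcal B)$ is null controllable. Its linear-quadratic feedback stabilizes it, which proves the second claim. ∎

## 2. Carleman estimates

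### 2.1. Preliminaries

Let $b\in C^\infty(\overline\Omega)$ be negative, and let $\sigma$ be either $t$ or $t+d(x)$. On $\{\sigma>0\}$ we set

$$
\mu=\sigma^{-10},\qquad\phi=b\mu,\qquad\lambda=\partial_t\phi=10|b|\sigma^{-11}.
$$

In Sections 2.1–2.4, $u$ is any real function that is smooth in $t$ with values in $H^2\cap H^1_0(\Omega)$ and vanishes for $\sigma\ge\delta$. We write $v=e^\phi u$ and $\Sigma=\mathbb R\times\Gamma$.

Weighted integrals are taken over $\{\sigma>0\}$. The weight vanishes to infinite order at $\sigma=0$, so no boundary term arises there. The constants $c,C>0$, and those implicit in $\lesssim$, may depend on $b$ but not on $u$ or on the small number $\delta$.

We use the four quantities

$$
\begin{aligned}
\mathcal I&=\iint\sigma^{-8}e^{2\phi}\big(|\nabla u|^2+\rho u_t^2+\sigma^{-22}u^2\big),&
\mathcal F&=\iint\sigma^{-7}e^{2\phi}|Lu|^2,\\
\mathcal D&=\int_\Sigma t^{-10}e^{2\phi}\big(|\nabla_{t,x}u|^2+t^{-22}u^2\big),&
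\mathcal G&=\int_\Sigma t^{-11}|\nabla_\Gamma v|^2,
\end{aligned}
$$

where $\nabla_\Gamma$ is the tangential gradient. The contributions of $\Omega_h$ and $\Omega_w$ to $\mathcal I$ are denoted by $\mathcal I_h$ and $\mathcal I_w$. Note that $\mathcal D$ is comparable to $\int_\Sigma\mu(|\nabla_{t,x}v|^2+\lambda^2v^2)$, with the trace taken from either side.

We next recall the classical pointwise identity behind Carleman estimates. Let $\langle\cdot,\cdot\rangle$ be a Euclidean or Minkowski product, $D$ the corresponding gradient, and $\Box=\operatorname{div}D$. Given a function $\theta$, set

$$
q=\langle D\phi,D\phi\rangle,\qquad m=\tfrac12\Box\phi+\theta,\qquad M=\langle D\phi,Dv\rangle+mv,
$$

$$
\mathcal Q_\pm(Y)=\phi''(Y,Y)\pm\theta\langle Y,Y\rangle,\qquad J=M\,Dv+\tfrac12\big(qv^2-\langle Dv,Dv\rangle\big)D\phi .
$$

Direct differentiation gives

$$
e^\phi\Box u=\Box v+qv-2M+2\theta v,\tag{5}
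$$

$$
-(\Box v+qv)M=\mathcal Q_+(Dv)+\mathcal Q_-(D\phi)v^2+v\langle Dm,Dv\rangle-\operatorname{div}J .\tag{6}
$$

The next lemma is the estimate of [7], with the boundary terms kept.

**Lemma 3.** *Let $\psi$ be smooth, with no critical point on a compact set $K\subset\overline{\Omega_h}$. There exists $\gamma_0$ such that the following holds. If $b=b_0+\kappa e^{\gamma\psi}$ near $K$, with $b_0$ constant, $\kappa>0$ and $\gamma\ge\gamma_0$, then for small $\delta$*

$$
c\,\mathcal I_h\le\mathcal F+C\iint_{x\in\Omega_h\setminus K}t^{-30}e^{2\phi}(|\nabla u|^2+u^2)+\int_{\mathbb R\times\partial\Omega_h}j,\tag{7}
$$

*where $|j|\le C\mu(|\nabla_{t,x}v|^2+\mu^2v^2)$. If in addition $b$ is constant on $\partial\Omega_h$ and its outward normal derivative $b_{\mathsf n}$ is negative, then*

$$
j\le-c\mu(v_{\mathsf n}^2+\mu^2v^2)+C\mu|\nabla_{\tan}v|^2+C\mu^{-1}v_t^2 .\tag{8}
$$

*Proof.* In $\Omega_h$ we have $\sigma=t$. We use (5) and (6) in the variable $x$, with the Euclidean product. With $M'=M+\frac12v_t$, they give

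$$
\begin{aligned}
M'e^\phi Lu={}&2M'^2-(2\theta+\lambda)vM'+\mathcal Q_+(\nabla v)+\big(\mathcal Q_-(\nabla\phi)+\tfrac14q_t\big)v^2+v\nabla m\cdot\nabla v\\
&-\operatorname{div}\big(J+\tfrac12v_t\nabla v\big)+\tfrac14\partial_t\big(|\nabla v|^2-qv^2\big).
\end{aligned}
$$

Let $k=1+\max_K|\psi''|$, $\tilde\mu=\kappa\gamma e^{\gamma\psi}\mu$ and $\theta=k\tilde\mu$. On $K$ we have $\phi''=\tilde\mu(\gamma\,d\psi\otimes d\psi+\psi'')$. Hence

$$
\mathcal Q_+(Y)\ge\tilde\mu|Y|^2,\qquad\mathcal Q_-(\nabla\phi)\ge\tilde\mu^3|\nabla\psi|^2(\gamma|\nabla\psi|^2-2k)\ge c\mu^3
$$

for large $\gamma$.

The two products containing $M'$ are handled by Young's inequality and the term $2M'^2$. The remaining errors are $O(|\nabla v|^2+t^{-22}v^2)$. For small $t$ they are absorbed by $\mu|\nabla v|^2+\mu^3v^2$. Outside $K$, all these terms are bounded below by $-C(\mu|\nabla v|^2+\mu^3v^2)$.

Integration gives (7) with $j=J\cdot\mathsf n+\frac12v_tv_{\mathsf n}$. Under the additional assumption,

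$$
j=\tfrac12\mu b_{\mathsf n}\big(v_{\mathsf n}^2+\mu^2b_{\mathsf n}^2v^2-|\nabla_{\tan}v|^2\big)+\big(mv+\tfrac12v_t\big)v_{\mathsf n},
$$

and (8) follows because $m=O(\mu)$. ∎

### 2.2. The tangential gradient on the interface

In both Carleman estimates below, the boundary term with the wrong sign is bounded by $\mathcal G$. The transmission conditions allow us to absorb it.

**Lemma 4.** *For either choice of $\sigma$, and for small $\delta$,*

$$
\mathcal G\lesssim\delta^{1/2}\mathcal D+\delta\,\mathcal I+\mathcal F .\tag{9}
$$

*Proof.* It suffices to prove, for $\sigma=t$, that

$$
\mathcal G\lesssim\delta^{1/2}\mathcal D+\iint t^{-7}e^{2bt^{-10}}\big(|Lu|^2+|\nabla u|^2+\rho u_t^2+t^{-22}u^2\big).\tag{10}
$$

Indeed, $\mathcal G$ and $\mathcal D$ do not depend on the choice of $\sigma$. The functions $s^{-7}e^{2bs^{-10}}$ and $s^{-29}e^{2bs^{-10}}$ are increasing on $(0,\delta)$, so $t$ may be replaced by $\sigma$ in the last integral.

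*Step 1: localization.* Let $P=e^\phi Le^{-\phi}$. We first assume that $v$ is supported in $\{h/2\le t\le2h\}$ and in a fixed chart of normal coordinates $(r,x')$. Set

$$
\Lambda=h^{-11},\qquad R=h\|Pv\|+\|\nabla v\|+\Lambda\|v\|,
$$

where $\|\cdot\|$ is the space-time $L^2$ norm. We claim that, for small $h$,

$$
\|\nabla_{x'}v\|_\Sigma^2\lesssim h^{3/2}\big(\|v_t\|_\Sigma^2+\Lambda^2\|v\|_\Sigma^2\big)+h^{-7}\Lambda^{-1}R^2 .\tag{11}
$$

To deduce (10), use a dyadic partition of unity in $t$ and a finite one in $x$ near $\Gamma$. The commutators of $P$ with these cutoffs are $O\big(h^{-1}(\rho|v_t|+|\nabla v|+\Lambda|v|)\big)$. Multiplying (11) by $\Lambda$ and summing over the pieces gives (10).

In the chart,

$$
P=\rho(\partial_t-\lambda)^2+(1-\rho)(\partial_t-\lambda)-\Delta_0+c_1\cdot\nabla+c_0,\qquad\Delta_0=\partial_r^2+\partial_i(g^{ij}\partial_j),
$$

where $i,j$ are tangential indices. We modify the coefficients outside the support of $v$ and extend them to $\mathbb R^{1+n}$, with $\rho=\mathbf 1_{r>0}$, so that:

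- $(g^{ij})$ is uniformly elliptic, independent of $t$, and constant for large $|x|$;
- $\lambda\ge c\Lambda$;
- $\lambda/\Lambda$, $c_1/(h\Lambda)$ and $c_0/(h\Lambda)^2$, as functions of $(t/h,x)$, are bounded in every $C^k$ uniformly in $h$ and are constant outside a fixed compact set.

*Step 2: frequency cutoff.* Let $\zeta=(\tau,\xi')$ be dual to $(t,x')$. Fix a smooth function $0\le\chi\le1$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $\Theta_\varepsilon$ be the Fourier multiplier with symbol

$$
\chi\Big(\frac{|\xi'|}{\varepsilon(\tau^2+\Lambda^2)^{1/2}}\Big).
$$

It commutes with $\rho$ and with all derivatives. The symbol is bounded, and its gradient is $O\big((\varepsilon+\varepsilon^{-1})/(\Lambda+|\zeta|)\big)$. Therefore

$$
|\Theta_\varepsilon(\zeta_1)-\Theta_\varepsilon(\zeta_2)|\le C(\varepsilon+\varepsilon^{-1})\frac{|\zeta_1-\zeta_2|}{\Lambda+|\zeta_2|}.
$$

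For a coefficient $a$, Young's convolution inequality then gives

$$
\|[\Theta_\varepsilon,a]w\|\le C(\varepsilon+\varepsilon^{-1})\Big(\sup_r\int|\zeta|\,d|\hat a|\Big)\,\big\|(\Lambda+|D_{t,x'}|)^{-1}w\big\|.\tag{12}
$$

The supremum is $O(1)$ for $g^{ij}$ and its derivatives, and $O(h^{-1})$ for the normalized coefficients listed above.

Take $\varepsilon=h^{3/4}$ and $V=\Theta_\varepsilon v$. By Plancherel's theorem, $\|\nabla_{x'}(v-V)\|^2_\Sigma$ is bounded by the first term on the right of (11). It remains to estimate $V$.

Applying (12) to each term of $P$ gives $\|[P,\Theta_\varepsilon]v\|\lesssim\varepsilon^{-1}(\|\nabla v\|+h^{-1}\Lambda\|v\|)$. Together with the Fourier support of $V$, this yields

$$
\|PV\|\lesssim h^{-2}R,\qquad\|V_t\|+\Lambda\|V\|\lesssim\varepsilon^{-1}\|\nabla V\| .\tag{13}
$$

*Step 3: energy estimate.* Let $W=(\partial_t-\lambda)V$, so that $\|W\|\lesssim\varepsilon^{-1}\|\nabla V\|$. Write $g(\cdot,\cdot)$ for the bilinear form of $-\Delta_0$. Integration by parts gives

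$$
\begin{aligned}
-(PV,W)=\iint\Big(&\rho\lambda W^2+\lambda\,g(\nabla V,\nabla V)-(1-\rho)W^2\\
&+V\,g(\nabla\lambda,\nabla V)-(c_1\cdot\nabla V+c_0V)W\Big).
\end{aligned}
$$

There is no term on $\Sigma$, because $V$ is $H^2$ across $r=0$. By (13), the last three terms are bounded by

$$
C\big(\varepsilon^{-2}+h\Lambda\varepsilon^{-1}+h^2\Lambda\varepsilon^{-2}\big)\|\nabla V\|^2\le Ch^{1/4}\Lambda\|\nabla V\|^2 .
$$

Hence $\Lambda\|\nabla V\|\lesssim\varepsilon^{-1}\|PV\|$. Setting $G=\rho V_{tt}-\Delta_0V$ and using (13) again, we obtain

$$
\Lambda\|\nabla V\|\lesssim h^{-3}R,\qquad\Lambda\|V_t\|+\Lambda^2\|V\|+\|G\|\lesssim h^{-4}R .\tag{14}
$$

*Step 4: traces.* We have

$$
(G,V_r)=\tfrac12\|V_t\|_\Sigma^2-\tfrac12\iint(\partial_rg^{ij})\,\partial_iV\,\partial_jV,\qquad\|V\|_\Sigma^2\le2\|V\|\|V_r\|.
$$

Thus (14) gives

$$
\|V_t\|_\Sigma^2+\Lambda^2\|V\|_\Sigma^2\lesssim h^{-7}\Lambda^{-1}R^2 .\tag{15}
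$$

Let $V_1=\Theta_{k_0}V$, where $k_0$ is a large constant independent of $h$. By Plancherel's theorem and (15), $\|\nabla_{x'}(V-V_1)\|_\Sigma^2\lesssim h^{-7}\Lambda^{-1}R^2$. Moreover,

$$
\Delta_0V_1=\rho\,\partial_t^2V_1-\Theta_{k_0}G+[\Delta_0,\Theta_{k_0}]V,\qquad\|\partial_t^2V_1\|\le k_0^{-2}\|\nabla^2V_1\| .
$$

For $k_0$ large, the $H^2$ estimate for $\Delta_0$ absorbs the first term on the right. With (12) and (14), it gives $\|\nabla^2V_1\|\lesssim h^{-4}R$. Consequently

$$
\|\nabla_{x'}V_1\|_\Sigma^2\le2\|\nabla V_1\|\|\nabla^2V_1\|\lesssim h^{-7}\Lambda^{-1}R^2 .
$$

This proves (11). ∎

### 2.3. From the control region across the interface

Let $x_*\in\omega\cap\Omega_w$ see $\Gamma$ along a segment $[x_\Gamma,x_*]$. After moving $x_*$ slightly towards $x_\Gamma$, we may assume that it lies strictly before the cut point of this normal segment. Then $r$ is smooth near the segment, and normal coordinates $(r,x')$ centred at $x_\Gamma$ are valid there.

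Let $\ell=d(x_*)$. For small $\eta>0$, the tube

$$
\mathcal T=\{-\eta\le r\le\ell+\eta,\ |x'|\le\eta\}
$$

is contained in $\Omega$, and its end $\mathcal T\cap\{r\ge\ell\}$ is contained in $\omega$. Near $\mathcal T$ we define

$$
\psi=r-(4\ell+2\eta)\frac{|x'|^2}{\eta^2},\qquad b=-1+\kappa\big(e^{\gamma\psi}-e^{-\gamma\eta/4}\big).\tag{16}
$$

Let $k=1+\max_{\mathcal T}|r''|$, and let $\gamma_0$ be given by Lemma 3 for $K=\mathcal T\cap\overline{\Omega_h}$. Fix $\gamma>\max(\gamma_0,2k)$. Since $b_{rr}=\gamma b_r$, we can then take $\kappa>0$ so small that

$$
b\le-\tfrac12,\qquad b_r>0,\qquad b_{rr}>2kb_r+4b_r^2/|b|\qquad\text{on }\mathcal T .\tag{17}
$$

We extend $b$ to a smooth negative function on $\overline\Omega$.

**Proposition 1.** *Let $\sigma=t+d(x)$ and let $b$ be given by (16). If $\delta$ is small and $u$ is supported in $\mathbb R\times\operatorname{int}\mathcal T$, then $\mathcal I\lesssim\mathcal F$.*

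*Proof.* On the wave side, $\sigma=t+r$. We use (5) and (6) with the Minkowski product $-dt^2+dx^2$, so that $\Box=-L$, and with $\theta=k\lambda$.

Write a space-time vector as $Y=(Y^0,\,Y^r\nabla r+Y')$ with $Y'\perp\nabla r$, and set $S=d\sigma(Y)=Y^0+Y^r$. Since $r''\nabla r=0$,

$$
\begin{aligned}
\langle Y,Y\rangle&=2SY^r-S^2+|Y'|^2,\qquad d\phi(Y)=\lambda S+\mu\,db(Y),\\
\phi''(Y,Y)&=\lambda\,r''(Y',Y')+\mu\,b''(Y,Y)-\frac{11\lambda}\sigma S^2-\frac{20\mu}\sigma S\,db(Y).
\end{aligned}\tag{18}
$$

*The form $\mathcal Q_+$.* Suppose first that $d\phi(Y)=0$, that is, $S=-(\mu/\lambda)\,db(Y)$. The last two terms of (18) then add up to $9\mu^2db(Y)^2/(\lambda\sigma)\ge0$. Since $\mu/\lambda=O(\sigma)$,

$$
\mathcal Q_+(Y)\ge\lambda|Y'|^2+\mu(b_{rr}-2kb_r)|Y^r|^2-C\mu\big(|Y^r||Y'|+|Y'|^2+\sigma|Y^r|^2\big).
$$

By (17), this is at least $c\mu|Y|^2$ for small $\sigma$, where $|Y|$ is the Euclidean norm.

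A general $Y$ differs from such a vector by $\lambda^{-1}d\phi(Y)\,\partial_t$, and the coefficients of $\mathcal Q_+$ are $O(\lambda/\sigma)$. Young's inequality therefore gives

$$
\mathcal Q_+(Y)\ge c\mu|Y|^2-C\sigma^8\,d\phi(Y)^2\qquad\text{for all }Y.\tag{19}
$$

*The form $\mathcal Q_-$.* For $Y=D\phi$ we have $S=\mu b_r$, $Y^r=\lambda+\mu b_r$ and $Y'=O(\mu)$. Also $q=2\lambda\mu b_r+\mu^2|\nabla b|^2$. Using $\mu/\sigma=\lambda/(10|b|)$ and (17), we find

$$
\mathcal Q_-(D\phi)=\mu\lambda^2\Big(b_{rr}-2kb_r-\frac{31\,b_r^2}{10|b|}+O(\sigma)\Big)\ge c\mu\lambda^2 .\tag{20}
$$

*Lower-order terms.* Since $\langle D\sigma,D\sigma\rangle=0$,

$$
\Box\phi=\lambda\Delta r+\mu\Delta b-20\mu b_r/\sigma .
$$

Hence $m=O(\lambda)$ and $|Dm|=O(\lambda/\sigma)$. Multiply (5) by $-M$, and use (6), (19), (20) and $d\phi(Dv)=M-mv$. The term $2M^2$ absorbs all the other occurrences of $M$. The remaining errors are $O\big(\sigma^{-1}(|Dv|^2+\lambda^2v^2)\big)$. For small $\sigma$ we obtain

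$$
c\mu\big(|\nabla_{t,x}v|^2+\lambda^2v^2\big)-\operatorname{div}J\le e^{2\phi}|Lu|^2 .\tag{21}
$$

*The interface.* The integral of $-\operatorname{div}J$ over $\{r>0\}$ equals $\int_\Sigma J\cdot\nabla r$. With $\phi_r=\lambda+\mu b_r$, we compute

$$
\begin{aligned}
J\cdot\nabla r={}&\frac\lambda2(v_r-v_t)^2+\frac{\mu b_r}2(v_r^2+v_t^2)+\frac{q\phi_r}2v^2\\
&-\frac{\phi_r}2|\nabla_\Gamma v|^2+(\mu\nabla_\Gamma b\cdot\nabla_\Gamma v+mv)v_r\\
\ge{}&c\mu\big(v_t^2+v_r^2+\lambda^2v^2\big)-C\lambda|\nabla_\Gamma v|^2 .
\end{aligned}
$$

Integrating (21) therefore gives $\mathcal I_w+\mathcal D\lesssim\mathcal F+\mathcal G$. Lemma 3 gives $\mathcal I_h\lesssim\mathcal F+\mathcal D$. Thus $\mathcal I+\mathcal D\lesssim\mathcal F+\mathcal G$, and Lemma 4 absorbs $\mathcal G$. ∎

### 2.4. From a ball in the heat domain to the whole system

Let $O\Subset\Omega_h$ be a ball. By [7, Lemma 1.1], there is a smooth function $\psi$ that is positive in $\Omega_h$, vanishes on $\partial\Omega_h$, and has no critical point in $K=\overline{\Omega_h}\setminus O$. We extend it smoothly to $\overline\Omega$.

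**Proposition 2.** *Let $\sigma=t$ and $b=b_0+\kappa e^{\gamma\psi}<0$, with $\kappa>0$ and $\gamma\ge\gamma_0$. For small $\delta$,*

$$
\mathcal I\lesssim\mathcal F+\mathcal I_O,\qquad\text{where}\quad\mathcal I_O=\iint_{x\in O}t^{-30}e^{2\phi}(|\nabla u|^2+u^2).
$$

*Proof.* Let $\Phi=t^{-10}e^{2\phi}$ and $\mathcal N=\int_\Sigma\Phi|\nabla u|^2$. On $\partial\Omega_h\cap\partial\Omega$ we have $v=0$, so $j\le0$ there. Hence (7) and (8) give

$$
\mathcal I_h+\mathcal N\lesssim\mathcal F+\mathcal I_O+\mathcal G+\delta\mathcal D .\tag{22}
$$

Let $Z$ be a smooth vector field compactly supported in $\Omega$, with $|Z|\le1$ and $Z=\nabla r$ on $\Gamma$. Since $|\nabla\Phi|\lesssim t^{-10}\Phi$, integration by parts over $x\in\Omega_w$ gives

$$
\begin{aligned}
\iint\Phi\,Lu\,\big(\tfrac12Z\cdot\nabla u-u_t\big)={}&\iint\Big(\tfrac12\Phi_t\big(|\nabla_{t,x}u|^2-u_t\,Z\cdot\nabla u\big)+O(t^{-10}\Phi)|\nabla_{t,x}u|^2\Big)\\
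&+\int_\Sigma\Phi\Big(\tfrac14\big(u_t^2+u_r^2-|\nabla_\Gamma u|^2\big)-u_tu_r\Big).
\end{aligned}
$$

As $\Phi_t\ge ct^{-11}\Phi$, it follows that

$$
\iint_{x\in\Omega_w}t^{-11}\Phi|\nabla_{t,x}u|^2+\int_\Sigma\Phi u_t^2\lesssim\mathcal F+\mathcal N .
$$

We also have $\partial_t(t^{-11}\Phi)\ge ct^{-22}\Phi$. For fixed $x$, one integration by parts and the Cauchy-Schwarz inequality yield $\int t^{-22}\Phi u^2\,dt\lesssim\int\Phi u_t^2\,dt$. Therefore $\mathcal I_w+\mathcal D\lesssim\mathcal F+\mathcal N$. We conclude by (22) and Lemma 4. ∎

### 2.5. Proof of Theorem 2

Choose the tube so that $\ell+2\eta<t_1$. Let $u$ be a free solution, and let $\mathcal O$ be its $H^1$ norm on the compact set

$$
[\eta,T-\ell/2]\times(\mathcal T\cap\{r\ge\ell\})\subset(0,T)\times(\omega\cap\Omega_w).
$$

Multiplying the wave equation by $\chi^2z$, with $\chi$ a cutoff equal to $1$ on this set, gives $\mathcal O^2\lesssim\int_0^T\!\int_\omega(z_t^2+z^2)$. Since $z(t)=z(T)-\int_t^Tz_t$,

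$$
\mathcal O^2\lesssim E(T)+\int_0^T\!\!\int_\omega z_t^2 .\tag{23}
$$

Move the origin of time to any $t_0\in[\ell+2\eta,T]$, and set

$$
N^2=\int_0^1e^{-2s^{-10}}E(s)\,ds .
$$

We will bound an integral with a strictly stronger weight by $N^2+\mathcal O^2$. From now on, $\delta<\min(1,\ell/2)$ is fixed in each application of a proposition. Constants may depend on it, but not on $t_0$ or $u$.

*Step 1: a priori bound.* Let $\sigma=t+d(x)$ and $\beta>1$. Comparing derivatives shows that

$$
\sigma^{-7}e^{-2\beta\sigma^{-10}}\le C\int_0^\sigma e^{-2s^{-10}}ds\qquad(0<\sigma<1).
$$

Fubini's theorem and Lemma 2 then give

$$
\iint_{x\in\mathcal T,\ 0<\sigma<1}\sigma^{-7}e^{-2\beta\sigma^{-10}}\big(|\nabla_{t,x}u|^2+u^2\big)\le C_\beta N^2 .\tag{24}
$$

Since $E$ is nonincreasing, we also have $E(s)\le C_sN^2$ for each $s>0$.

*Step 2: improvement near one point.* Let $\chi_0\in C_c^\infty(\operatorname{int}\mathcal T)$ equal $1$ on $\{-\eta/2\le r\le\ell,\ |x'|\le\eta/2\}$. Let $\chi_1(t,x)$ be smooth, equal to $1$ for $\sigma\le\delta/2$ and to $0$ for $\sigma\ge\delta$. We apply Proposition 1 to $\chi_0\chi_1u$.

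The function $L(\chi_0\chi_1u)$ is bounded by $C(|\nabla_{t,x}u|+|u|)$. Each point of its support lies in one of three regions:

- The region $r\ge\ell$ contributes at most $C\mathcal O^2$ to $\mathcal F$.
- In the region $\psi\le-\eta/2$, (16) gives $b\le-\beta$ for some $\beta>1$. By (24), it contributes at most $CN^2$.
- The region $\sigma\ge\delta/2$ contributes at most $CN^2$, again by (24).

On the other hand, $b(x_\Gamma)>-1$. Hence there are a ball $O\Subset\Omega_h$ close to $x_\Gamma$ and a number $\beta_1\in(0,1)$ such that

$$
\int_0^1\!\!\int_Oe^{-2\beta_1t^{-10}}(|\nabla u|^2+u^2)\lesssim N^2+\mathcal O^2 .\tag{25}
$$

*Step 3: improvement everywhere.* Choose $\beta_1<\beta_2<\beta_3<1$. In Proposition 2, fix $\gamma$, and then choose $b_0$ and a small $\kappa$ so that $-\beta_3\le b\le-\beta_2$ on $\overline\Omega$.

Apply that proposition to $u$ multiplied by a time cutoff equal to $1$ near $t=0$. The term $\mathcal F$ involves only times bounded away from $0$, so it is at most $CN^2$. The term $\mathcal I_O$ is controlled by (25). Therefore

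$$
\int_0^1e^{-2\beta_3t^{-10}}E(t)\,dt\le C_0(N^2+\mathcal O^2).\tag{26}
$$

*Step 4: absorption.* Split the integral defining $N^2$ at time $2s$. By (26),

$$
N^2\le C_0\,e^{-2(1-\beta_3)(2s)^{-10}}(N^2+\mathcal O^2)+E(2s).
$$

Fix $s>0$ so small that the coefficient of $N^2+\mathcal O^2$ is at most $1/2$ and that $\ell+2\eta+s\le t_1$. Then $E(s)\lesssim N^2\lesssim\mathcal O^2+E(2s)$.

Returning to the original time and letting $t_0$ vary, we have proved

$$
E(t)\le C\big(\mathcal O^2+E(t+s)\big)\qquad\text{for all }t\in[t_1,T].
$$

Finitely many iterations, the monotonicity of $E$ and (23) give (4). ∎

## 3. High-frequency waves

### 3.1. Reflection on the interface

We first show that high-frequency waves lose no energy in the heat domain.

**Lemma 5.** *For every $T>0$, free solutions satisfy $\|\partial_tu\|^2_{L^2((0,T)\times\Gamma)}\le C_TE(0)$. If a sequence of initial data tends weakly to $0$ in $\mathcal H$, then $\partial_ty_k\to0$ in $L^2((s,T)\times\Omega_h)$ for every $s>0$. One may take $s=0$ if, in addition, $\Delta u_k(0)\to0$ in $L^2(\Omega_h)$.*

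*Proof.* Multiply $Lu=0$ by $Z\cdot\nabla u$, with $Z$ as in Section 2.4, and integrate over $(0,T)\times\Omega$. Since $u(t)\in H^2(\Omega)$, the Laplacian produces no term on $\Gamma$. The term $\rho u_{tt}$ produces $\frac12\int_0^T\!\int_\Gamma u_t^2$. By (2), all the other terms are $O(E(0))$. This proves the trace estimate.

The function $\partial_ty$ solves the heat equation, so

$$
\partial_ty=e^{t\Delta_D}\Delta y(0)+\mathcal P(\partial_tu|_\Gamma).
$$

Here $\Delta_D$ is the Dirichlet Laplacian of $\Omega_h$, and $\mathcal P$ solves the heat equation with prescribed Dirichlet data on $\Gamma$ and all other data zero.

The operator $\mathcal P:L^2((0,T)\times\Gamma)\to L^2((0,T)\times\Omega_h)$ is compact. Indeed, up to sign, its adjoint maps an $L^2$ source to the normal derivative of the solution of the backward heat equation. This derivative is bounded in $L^2_tH^{1/2}_x\cap H^{1/4}_tL^2_x$ [17, Chapter 4].

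Finally, $g\mapsto e^{t\Delta_D}g$ is compact from $H^{-1}(\Omega_h)$ to $L^2((s,T)\times\Omega_h)$ for $s>0$, and bounded for $s=0$. The convergence claims follow. ∎

Given $\mathcal X\in\mathcal H$, let $u_{\mathcal X}$ be the free solution starting at $\mathcal X$. We define the *two-sided extension* of $\mathcal X$ by

$$
U(t)=u_{\mathcal X}(t)\quad(t\ge0),\qquad U(t)=u_{\mathcal J\mathcal X}(-t)\quad(t\le0).
$$

On $\mathbb R\times\Omega$ it satisfies

$$
\rho\,\partial_t^2U-\Delta U=F,\qquad F=-\operatorname{sgn}(t)(1-\rho)\,\partial_tU .\tag{27}
$$

We extend $U$ by zero outside $\Omega$.

**Proposition 3.** *Let $\mathcal X_k=(u_{0,k},u_{1,k})\rightharpoonup0$ in $\mathcal H$, with $\Delta u_{0,k}\to0$ in $L^2(\Omega_h)$. Let $\mathfrak m$ be an $H^1$ microlocal defect measure [8] of the two-sided extensions $U_k$. Then the support of $\mathfrak m$ is a union of maximal generalized bicharacteristics of the wave operator over $\mathbb R\times\overline{\Omega_w}$.*

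*Proof.* By Lemma 5, $(1-\rho)\partial_tU_k$ and $F_k$ tend to $0$ in $L^2_{\rm loc}(\mathbb R^{1+n})$, and $\partial_tU_k|_\Gamma\rightharpoonup0$ in $L^2_{\rm loc}(\Sigma)$. After a sufficiently fine mollification in time, we may assume that $U_k\in C^\infty(\mathbb R;H^2(\Omega))$. This preserves these properties, the measure, and the first equation in (27).

*Location of the measure.* Multiplying (27) by $\chi U_k$, with $\chi$ a cutoff, shows that $U_k\to0$ in $H^1$ locally away from $\mathbb R\times\overline{\Omega_w}$. In $\mathbb R\times\Omega$,

$$
(\partial_t^2-\Delta)U_k=F_k+\partial_t\big((1-\rho)\partial_tU_k\big)\longrightarrow0\quad\text{in }H^{-1}_{\rm loc}.
$$

The same convergence holds across $\partial\Omega_w\setminus\Gamma$. There the extension by zero adds a single layer with density $\partial_{\mathsf n}U_k$, which is weakly null in $L^2_{\rm loc}$ by the usual hidden regularity.

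Thus $\mathfrak m$ lies over $\mathbb R\times\overline{\Omega_w}$ and is carried by $\{p=0\}$, where $p=|\xi|^2-\tau^2$. We regard it as a measure on $\{|\tau|=|\xi|=1\}$, normalized so that

$$
(BU_k,U_k)\to\int\sigma_2(B)\,d\mathfrak m\tag{28}
$$

for compactly supported pseudodifferential operators $B$ of order two with principal symbol $\sigma_2(B)$.

In normal coordinates, (28) also holds for $B=\sum_{j\le2}B_jD_r^j$, where $B_j$ is tangential of order $2-j$ and $D_r=-i\partial_r$. To see this, cut off a conic neighbourhood of $\{\tau=0,\ \xi'=0\}$, in which $U_k\to0$ in $H^1$, and apply [10, Theorem 18.1.35].

*Transport equation.* We verify equation (32) of the Appendix, which is local. Inside $\Omega_w$ and near the Dirichlet boundary, $U_k$ solves the ordinary wave equation. There (32) is the classical commutator identity of [9] (see also [4]), with $\nu$ the defect measure of $\partial_{\mathsf n}U_k$.

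Near $\Gamma$, let $\nu\ge0$ be the $L^2$ defect measure of $\partial_tU_k|_\Gamma$, along a subsequence. Let $A=A_0+A_1D_r$, where $A_0$ and $A_1$ are compactly supported tangential operators of orders $1$ and $0$, with principal symbols $a_0$ and $a_1$. Integration by parts in (27) gives

$$
\begin{aligned}
i(AU_k,F_k)-i(F_k,A^*U_k)={}&\big(i[\partial_t^2-\Delta,A]U_k,U_k\big)\\
&-\big(i[\partial_t^2,A]U_k,U_k\big)_{\{r<0\}}-(A_1\partial_t^2U_k,U_k)_\Sigma .
\end{aligned}
$$

The left side tends to $0$. With $\dot A=[\partial_t,A]$ we have $[\partial_t^2,A]=2\partial_t\dot A-[\partial_t,\dot A]$. Hence the term over $\{r<0\}$ also tends to $0$, because $U_k$ and $\partial_tU_k$ do so in $L^2$ there. The last term, including its sign, equals $(A_1\partial_tU_k,\partial_tU_k)_\Sigma+o(1)$. Therefore

$$
\int H_p(a_0+a_1\xi_r)\,d\mathfrak m=-\int a_1\,d\nu .\tag{29}
$$

Taking $a_0=0$ and $a_1\ge0$ supported in $\{|\xi'|>|\tau|\}$ shows that $\nu$ is carried by $\{|\xi'|\le|\tau|\}$. We may therefore regard $\nu$ as a measure on $\{|\tau|=1\}$.

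Let now $a$ be any test function supported in the chart. On $\{|\tau|=1\}$, the Malgrange division theorem gives

$$
a=a_0+a_1\xi_r+a_2p,
$$

with $a_0,a_1$ independent of $\xi_r$. We cut off $a_0,a_1$ for large $|\xi'|$ and extend them homogeneously. The field $H_p$ is tangent to $\{|\tau|=1\}$, and $H_p(a_2p)=pH_pa_2$ vanishes on the support of $\mathfrak m$. On the support of $\nu$, the function $a_1$ is the difference quotient in (32). Thus (29) gives (32), and Theorem 4 applies. ∎

### 3.2. Proof of Theorem 1

*Sufficiency.* Choose $t_1>d_1$ so that $t_2=t_1-d_0$ satisfies $T-t_2>T_\omega$. Let $\operatorname{dist}_w$ be the path distance in $\overline{\Omega_w}$. Considering a ray that passes through $x$ at the middle of a time interval, we see that

$$
\operatorname{dist}_w(x,\omega)\le T_\omega/2\qquad\text{for all }x\in\overline{\Omega_w}.\tag{30}
$$

In particular $T_\omega\ge2d_0$, and so $t_1<T$.

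Suppose that (3) fails. Then there are free solutions $u_k$ with

$$
E_k(T)=1,\qquad\int_0^T\!\!\int_\omega|\partial_tz_k|^2\to0 .
$$

By Theorem 2, $E_k(t_1)$ is bounded. By Lemma 2, along a subsequence, $\mathcal X_k(t_1)$ converges weakly and $u_k\rightharpoonup u$ in $H^1(Q_{t_1}\cap\{0<t<T\})$. The limit solves $Lu=0$ on this set and is a free solution for $t\ge t_1$. It satisfies $u_t=0$ on $(t_2,T)\times\omega$.

We first show that the state of $u$ at time $T$ is zero. Let $t_m=(t_2+T)/2$ and

$$
\mathcal K=\big\{(t,x)\in\mathbb R\times\Omega_w\ \big|\ |t-t_m|+\operatorname{dist}_w(x,\omega)<(T-t_2)/2\big\}.
$$

Since $\operatorname{dist}_w(x,\omega)\ge d_0-d(x)$, we have $\mathcal K\subset Q_{t_1}\cap\{0<t<T\}$. The Holmgren-John uniqueness theorem [12], applied along polygonal paths issuing from $\omega$, gives $u_t=0$ in $\mathcal K$.

By (30), $\mathcal K$ contains $I\times\Omega_w$ for some open interval $I$, and necessarily $I\subset(t_1,T)$. On $I\times\Omega$, the equation $Lu=0$ reduces to $u_t=\Delta u$. Hence $u_t$ is analytic in $x$. It vanishes in $\Omega_w$, and thus in $\Omega$. For $t\in I$, the function $u(t)\in H^1_0(\Omega)$ is then harmonic, and therefore zero. It follows that $u=0$ at all later times.

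Next, let $w_k=u_k-u$. The states of $w_k$ at time $t_1$ tend weakly to $0$. By Lemma 5, along a further subsequence, $\Delta w_k(t)=\partial_tw_k(t)\to0$ in $L^2(\Omega_h)$ for almost every $t\in(t_1,T)$. Choose such a time $t_1'$ with $T-(t_1'-d_0)>T_\omega$.

Let $U_k$ be the two-sided extension of the state of $w_k$ from time $t_1'$, and let $\mathfrak m$ be a defect measure of $U_k$. On $Q_{t_1'}\cap\{0<t<T\}$, each $u_k$ agrees with its own two-sided extension from $t_1'$, by Lemma 2. The same holds for $u$ by weak continuity. Thus $U_k=w_k$ on this set, and

$$
\partial_tU_k\to0\quad\text{in }L^2\big((t_1'-d_0,T)\times\omega\big).
$$

Moreover, $\partial_tU_k\to0$ outside $\Omega_w$, and $\tau\ne0$ on the support of $\mathfrak m$. Hence $\mathfrak m$ vanishes over $(t_1'-d_0,T)\times\omega$, including over the points of $\omega\cap\partial\Omega_w$.

Every ray meets $\omega$ during this time interval, so Proposition 3 gives $\mathfrak m=0$. Thus $w_k\to0$ in $H^1((t_1',T)\times\Omega)$. By monotonicity, the energy of $w_k$ at time $T$ tends to $0$. But this energy equals $E_k(T)=1$. This contradiction proves (3).

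*Necessity.* Under the finite-order assumption, generalized bicharacteristics are unique and depend continuously on their initial data [10, Section 24.3]. We may therefore assume that the ray avoiding $\overline\omega$ starts from an interior point $x_0\in\Omega_w$, in a unit direction $\xi_0$. For a nonzero $\chi\in C_c^\infty(\mathbb R^n)$, set

$$
\varphi_k=k^{n/8-1}\chi\big(k^{1/4}(x-x_0-t\xi_0)\big)\,e^{ik(\xi_0\cdot x-t)} .
$$

Let $\mathcal X_k$ be the Cauchy data of $\varphi_k$ at $t=0$. We may use complex data, since (3) extends to them. These data are supported in $\Omega_w$ for large $k$, tend weakly to $0$, and have energy tending to a positive limit.

We have $\|(\partial_t^2-\Delta)\varphi_k(t)\|_{L^2}=O(k^{-1/2})$. By the energy estimate and finite speed of propagation, $U_k-\varphi_k\to0$ in $H^1$ for small $|t|$. Near $t=0$, the measure $\mathfrak m$ is thus carried by the bicharacteristic above the chosen ray. By Proposition 3 and uniqueness, this remains true for all times.

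The right side of (3) therefore tends to $0$. On the other hand, (2) and Lemma 5 give $E_k(T)-E_k(0)\to0$. Hence (3) fails. ∎

## 4. Extension to boundary control, and the velocity coupling

Theorem 1 yields a multidimensional version of the boundary control result of [24]. Convexity of $\Omega$ is not needed here.

**Corollary 2.** *Assume that $\partial\Omega_h=\Gamma$, and that no ray of $\mathbb R^n\setminus\Omega_h$ stays in $\overline\Omega$ during a time interval of length $T_0$. Let $T>T_0$. Then every $\mathcal X_0\in\mathcal H$ can be steered to $0$ in time $T$, along a finite-energy solution of $Lu=0$, by a Dirichlet control $u|_{\partial\Omega}\in C([0,T];H^{1/2}(\partial\Omega))$.*

*Proof.* Let $\tilde\Omega$ be an open ball containing $\overline\Omega$, and extend the data by zero. Apply Theorem 1 in $\tilde\Omega$, with the same heat domain and with $\omega=\overline{\tilde\Omega}\setminus\overline\Omega$. We have $T_\omega\le T_0$. The restriction of the controlled solution to $\Omega$ has the required properties. ∎

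We turn to the second model of [21, 23], in which the transmission conditions are

$$
y=\partial_tz,\qquad\partial_ry=\partial_rz\qquad\text{on }\Gamma .\tag{31}
$$

Its state $(y,z,\partial_tz)$ belongs to $L^2(\Omega_h)\times H^1(\Omega_w)\times L^2(\Omega_w)$, with $z=0$ on $\partial\Omega_w\setminus\Gamma$. The semigroup generator is $\mathcal A'(y,z,z_1)=(\Delta y,z_1,\Delta z)$; see [23]. Elements of its domain have $H^1$ components that vanish on $\partial\Omega$. They satisfy $\Delta y,\Delta z\in L^2$, together with $y=z_1$ and $\partial_ry=\partial_rz$ on $\Gamma$.

In dimension one, this model is null controllable from the wave end [21]. In higher dimension, the loss of compactness observed in [23] becomes an obstruction to control.

**Theorem 3.** *Let $n\ge2$ and $T>0$. Consider the coupling (31), with $L^2$ controls allowed to act on both equations and on the whole of $\Omega$. If an initial state can be steered to $0$ in time $T$, then its displacement $z_0$ satisfies $z_0|_\Gamma\in H^{3/2}(\Gamma)$. Consequently, the system is not null controllable in the energy space in any time.*

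*Proof.* Let $\mathcal X(t)$ be a controlled solution with $\mathcal X(T)=0$. Since $e^t\mathcal X(t)$ is a mild solution for $\mathcal A'+1$, the vector

$$
(\hat y,\hat z,\hat z_1)=\int_0^Te^t\mathcal X(t)\,dt
$$

belongs to $D(\mathcal A')$. The second component of the equation contains no control, and it gives $\hat z_1+\hat z=-z_0$. Hence $z_0=-(\hat y+\hat z)$ on $\Gamma$.

Let $N_h$ and $N_w$ be the Dirichlet-to-Neumann maps on $\Gamma$ of $\Omega_h$ and $\Omega_w$, with zero data on $\partial\Omega$. Both are classical elliptic pseudodifferential operators of order one with principal symbol $|\xi'|$ [20, Chapter 7, Section 11].

Each of $\hat y$ and $\hat z$ differs from the harmonic extension of its trace by an $H^2$ function. The condition $\partial_r\hat y=\partial_r\hat z$ therefore gives $N_h\hat y+N_w\hat z\in H^{1/2}(\Gamma)$. Since $N_w-N_h$ has order zero, $N_h(\hat y+\hat z)\in H^{1/2}(\Gamma)$. By ellipticity, $z_0|_\Gamma\in H^{3/2}(\Gamma)$.

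The traces of finite-energy displacements fill $H^{1/2}(\Gamma)$, which is strictly larger when $n\ge2$. ∎

## 5. Conclusion

For the coupling $y=z$, the geometric control condition in the wave domain gives null controllability of the whole system, provided that one point of the control region sees the interface. For an immersed solid or a convex container, the control time is that of the wave equation. For the coupling $y=\partial_tz$, null controllability with distributed $L^2$ controls fails in every dimension $n\ge2$, so the one-dimensional positive results do not carry over to that model.

Three questions are not settled here. First, we do not know whether the visibility assumption can be removed. The shortest path from $\omega$ to $\Gamma$ may then creep along $\partial\Omega$, and the weight of Section 2.3 is not available. Second, interfaces that meet $\partial\Omega$ create corners, which the present proof does not cover. Third, for the coupling (31), it is natural to ask whether null controllability holds modulo the interface modes responsible for Theorem 3.

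## Appendix. Propagation of the support of a measure

We state the result used in Proposition 3. It is the main theorem of Burq, Dehman and Le Rousseau [3], specialized to a smooth Euclidean domain. For boundaries with finite-order contacts, see also [4].

Let $p=|\xi|^2-\tau^2$. At a point of $\partial\Omega_w$, write $\xi=(\xi',\xi_r)$, where $\xi_r$ is the inward normal component. For $\varrho=(t,x,\tau,\xi')$ with $|\xi'|\le|\tau|$, let $\varrho^\pm$ be the points of $\{p=0\}$ above $\varrho$. Their normal components are $\xi_r^\pm=\pm(\tau^2-|\xi'|^2)^{1/2}$.

**Theorem 4 ([3]).** *Let $\mathfrak m$ be a nonnegative Radon measure on $T^*\mathbb R^{1+n}$, supported in $\{p=0,\ \tau\ne0,\ x\in\overline{\Omega_w}\}$. Let $\nu$ be a nonnegative Radon measure on $T^*(\mathbb R\times\partial\Omega_w)$, supported in $\{|\xi'|\le|\tau|,\ \tau\neq0\}$. Assume that*

$$
\int H_pa\,d\mathfrak m=-\int\frac{a(\varrho^+)-a(\varrho^-)}{\xi_r^+-\xi_r^-}\,d\nu(\varrho)\qquad\text{for all }a\in C_c^\infty(T^*\mathbb R^{1+n}),\tag{32}
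$$

*where the quotient means $\partial_{\xi_r}a$ when $\varrho^+=\varrho^-$. Then the support of $\mathfrak m$ is a union of maximal generalized bicharacteristics.*
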